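\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Regularization by a random constant]{Regularization by a random constant:\\ the sharp threshold for incompressible drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study differential equations with a singular divergence-free drift $b$ and a regular additive noise, and show that the noise may be as regular as a straight line. If $b\in L^p_tW^{s,p}_x$ with $1<p\le2$ and $s>1/p$, then for almost every constant vector $v$ the field $b+v$ has a unique flow in the sense of DiPerna and Lions. In particular, any regularity above half a derivative in $L^2$ is enough. No Lipschitz noise can lower the threshold $\max\{1/2,1/p\}$. If $b\in L^\infty_t\cC^\alpha_x$ with $\alpha>d/(d+1)$, then for almost every $v$ and almost every initial point the solution is unique among all continuous curves. The results apply to Gaussian noises of arbitrary smoothness, including fractional Brownian motion with $H>1$, and yield a polynomial convergence rate for an Euler scheme.
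\end{abstract}
\maketitle

\section{Introduction}

For $H\in(1,\infty)\setminus\mathbb Z$, the fractional Brownian motion $B^H$ is the $\lfloor H\rfloor$-fold integral of the Mandelbrot--van Ness process of index $H-\lfloor H\rfloor$. It has $\cC^1$ paths, and
\begin{equation}\label{eq:fbm}
B^H_t=\bar B_t+c_H\int_0^t(t-u)^{H-\frac12}\dd W_u ,
\end{equation}
where $W$ is a Brownian motion and $\bar B$ is independent of $W$. Consider the equation
\begin{equation}\label{eq:main}
X_t=x+\int_0^tb(u,X_u)\dd u+Z_t,\qquad t\in[0,1].
\end{equation}
Gerencs\'er \cite{Ger} proved that for $Z=B^H$ it is strongly well posed when $b\in\cC^\alpha$ and $\alpha>1-\frac1{2H}$. This is the condition found in \cite{CG} for $H<1$; see \cite{GaGe} for the corresponding flows. Under the same condition, Song, Ling and Wang \cite{SLW} showed that the Euler--Maruyama scheme converges with exact order $n^{-1}$.

These proofs rest on local nondeterminism: in time $t$ the noise produces a fresh fluctuation of size $t^H$. The exponent $1-\frac1{2H}$ tends to $1$ as $H\to\infty$, and so does the exponent $1-\frac1H$ suggested by scaling. Both indicate that regularization disappears as the noise becomes smooth. On the other hand, the counterexample of Hess-Childs and Rowan \cite{HR}, which is divergence-free and applies to every Lipschitz noise, requires $\alpha<\frac12$. It is therefore natural to ask how regular the noise may be, and how rough the drift may then be.

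We answer both questions for flows of divergence-free drifts. The noise $Z_t=tv$, with a single random vector $v$, already regularizes every such drift in $L^2_tH^s_x$ with $s>\frac12$, and no Lipschitz noise reaches below this exponent. The drift may be discontinuous and unbounded, and the result holds for every $H>1$ once the equation is started at a positive time. For $H>2$ this goes below the scaling exponent.

The statement can also be read without probability. The theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{Amb} needs one derivative of $b$, and it breaks down with less \cite{Aiz,Dep}. Our theorem says that every counterexample in $L^p_tW^{s,p}_x$ with $s>\max\{\frac12,\frac1p\}$ is destroyed by adding almost any constant.

The difficulty is that $tv$ has no unpredictable part, so stochastic sewing and Girsanov's theorem are both unavailable. We use the half derivative gained by velocity averaging \cite{GLPS,DLM}. It has to be gained along the solutions themselves, which are not straight lines and whose dependence on $v$ is the object under study. We obtain it by an induction over frequencies, discarding a small set of pairs $(x,v)$ at each step.

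We close with some related work. Colombo, Hess-Childs and Rowan \cite{CHR} found the threshold $\frac12$ for autonomous random fields with a multiscale finite range decomposition, away from their zeros. There the drift is random at every scale, whereas here it is arbitrary and only $d$ numbers are random. Champagnat and Jabin \cite{CJ} used oscillations along trajectories to treat Newton's equation with forces in $H^{3/4}$. Generic uniqueness was proved in the sense of Baire by Lions \cite{Lio}, and for almost every irregular additive perturbation by Galeati and Gubinelli \cite{GaGu}.

\subsection*{Organization of the paper}
Section \ref{sec:results} contains the notation and the results. The deterministic tools are collected in Section \ref{sec:tools}. Section \ref{sec:proof} proves well-posedness and the convergence rates, and Section \ref{sec:optimal} proves optimality. Gaussian noises are treated in Appendix \ref{app}.

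\section{Preliminaries and main results}\label{sec:results}
\subsection{Preliminaries}
Let $d\ge2$ and $\T^d=\R^d/2\pi\mathbb Z^d$, with normalized Lebesgue measure $|\cdot|$. Functions and sets on $\T^d$ are identified with periodic ones on $\R^d$, and curves take values in $\R^d$. The left endpoint of a compact interval $I$ is denoted by $t_I$. We write $a\lesssim a'$ for $a\le Ca'$, where $C$ does not depend on the frequencies, intervals and test functions under consideration.

Fix a smooth even function $\varphi$ which equals $1$ for $|\xi|\le\frac12$ and $0$ for $|\xi|\ge1$. For $k\ge0$ put
\[
b^k=\varphi(2^{-k}D_x)b,\qquad b^{-1}=0,\qquad b_k=b^k-b^{k-1}.
\]
These are trigonometric polynomials in $x$, so they extend to $x\in\mathbb C^d$. For $k\geq1$ the spectrum of $b_k$ lies in $2^{k-2}\le|\xi|\le2^k$. For $0<s<1$ we use the norm $\|b\|^p_{W^{s,p}}=\sum_k2^{ksp}\|b_k\|_{L^p}^p$, which is equivalent to the Slobodeckij norm, and $H^s=W^{s,2}$. If $f$ has spectrum in $|\xi|\le2^k$, Bernstein's inequality gives
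\begin{equation}\label{eq:bern}
\|\partial^\beta f\|_{L^p}\le(C2^k)^{|\beta|}\|f\|_{L^p},\qquad \beta\in\mathbb N^d,\ 1\le p\le\infty.
\end{equation}

For $q\in(1,2)$ let $[z]_I$ be the $q$-variation of a continuous complex-valued path on $I$, and let $\|z\|_I=\sup_I|z|+[z]_I$. This norm is complete and satisfies $\|zz'\|_I\le\|z\|_I\|z'\|_I$. The Young--Lo\`eve estimate \cite[Chapter 6]{FV} gives a constant $C_0=C_0(q)$ such that
\begin{equation}\label{eq:young}
\Big\|\int_{t_I}^\cdot z\dd A\Big\|_I\le C_0\|z\|_I[A]_I .
\end{equation}

\begin{definition}
Fix a continuous path $Z$ with $Z_0=0$. A \emph{regular solution} is a random continuous curve $Y$ which almost surely satisfies \eqref{eq:main} with $x=Y_0$, and for which there is $L<\infty$ with $\PP(Y_t\in A)\le L|A|$ for all $t$ and all Borel sets $A\subset\T^d$. Equation \eqref{eq:main} is \emph{well posed} if there is a Borel map $x\mapsto X(x)$, called its \emph{flow}, such that
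\begin{itemize}
\item $X(x)$ solves \eqref{eq:main} for almost every $x$;
\item each $X_t$ induces a measure-preserving map of $\T^d$;
\item every regular solution satisfies $Y=X(Y_0)$ almost surely.
\end{itemize}
\end{definition}

No adaptedness is required of $Y$. For Lipschitz $Z$ we also consider the transport equation
\begin{equation}\label{eq:transport}
\partial_t\rho+\operatorname{div}\big((b+\dot Z)\rho\big)=0 ,
\end{equation}
whose bounded weak solutions are taken weakly continuous in time. The superposition principle \cite[Theorem 3.4]{AC}, applied on $\T^d\subset\R^{2d}$, says the following. If a weak solution consists of probability densities and $(b+\dot Z)\rho$ is integrable, then $\rho_t$ is the density at time $t$ of a random solution of \eqref{eq:main}. Adding a constant to $\rho$ and normalizing, we see that if $b$ is integrable and divergence-free and \eqref{eq:main} is well posed, then every bounded solution satisfies
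\begin{equation}\label{eq:push}
\rho_t\dd x=(X_t)_\#(\rho_0\dd x).
\end{equation}

\subsection{Main results}
\begin{assumption}\label{ass}
Let $1<p\le2$ and $\frac1p<s<1$. The noise is
\[
Z_t=w_t+h(t)v,\qquad v\in\R^d,
\]
where $w$ is a continuous path, $h\in\cC^1([0,1];\R)$, $w_0=0$, $h(0)=0$, and $h'>0$ on $(0,1]$. The drift $b:[0,1]\times\T^d\to\R^d$ is Borel and divergence-free, and
\[
\int_0^1\|b(t)\|_{W^{s,p}}^p\,h'(t)^{1-p}\dd t<\infty .
\]
\end{assumption}

The basic case is $Z_t=tv$ and $b\in L^p_tW^{s,p}_x$. Let $X^k(x)$ denote the solution of \eqref{eq:main} with $b^k$ in place of $b$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the following holds for almost every $v\in\R^d$.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:main} is well posed.
\item[(ii)] For almost every $x$ and every $\kappa<s-\frac1p$,
\[
\sup_{k\ge0}\ \sup_{t\in[0,1]}2^{k(1+\kappa)}|X^k_t(x)-X_t(x)|<\infty .
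\]
\item[(iii)] Outside a set of arbitrarily small measure, the maps $X_t$ are bi-Lipschitz, uniformly in $t$.
\item[(iv)] If $w$ is Lipschitz, then \eqref{eq:transport} has exactly one bounded solution for each $\rho_0\in L^\infty$, and $\rho_t\circ X_t=\rho_0$.
\end{enumerate}
\end{theorem}

For $p>2$ the theorem applies with $p=2$, so the condition is $s>\max\{\frac12,\frac1p\}$. With more regularity we obtain uniqueness in the classical sense.

\begin{theorem}\label{thm:all}
Let $Z$ be as in Assumption \ref{ass}, with $h'(0)>0$. Let $b\in L^\infty_t\cC^\alpha_x$ be divergence-free, with $\frac d{d+1}<\alpha<1$. Then for almost every $(x,v)$, equation \eqref{eq:main} has exactly one continuous solution.
\end{theorem}

Let $\tau_n(t)=\lfloor nt\rfloor/n$. By the Arzel\`a--Ascoli theorem, the plain Euler scheme converges for almost every $(x,v)$ in the setting of Theorem \ref{thm:all}. In the setting of Theorem \ref{thm:main} we truncate the frequencies:
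\begin{equation}\label{eq:euler}
\bar X^n_t=x+\int_0^tb^{k}(u,\bar X^n_{\tau_n(u)})\dd u+Z_t,\qquad k=\Big\lfloor\frac p{2p-1}\log_2n\Big\rfloor .
\end{equation}

\begin{theorem}\label{thm:euler}
Let Assumption \ref{ass} hold, with $b$ bounded and $w$ Lipschitz. For almost every $(x,v)$ and every $\gamma<\frac{p+sp-1}{2p-1}$ there is $C<\infty$ such that
\[
\sup_{t\in[0,1]}|\bar X^n_t-X_t|\le Cn^{-\gamma},\qquad n\ge1.
\]
For $p=2$ the condition reads $\gamma<(1+2s)/3$.
\end{theorem}

\begin{corollary}\label{cor:gauss}
\leavevmode
\begin{enumerate}
\item[(a)] Let $Z$ be a centered Gaussian process with independent identically distributed coordinates and $\cC^1$ paths, with $Z_0=0$ and $\E|\dot Z_t|^2>0$ for all $t\in[0,1]$. If $b\in L^p_tW^{s,p}_x$ is divergence-free, $1<p\le2$ and $\frac1p<s<1$, then \eqref{eq:main} is almost surely well posed. If $b$ is as in Theorem \ref{thm:all}, then almost surely the solution is unique for almost every $x$.
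\item[(b)] Let $Z=B^H$ with $H\in(1,\infty)\setminus\mathbb Z$. Let $b\in L^\infty_tW^{s,p}_x$ be divergence-free, with $1<p\le2$ and $1-\frac1H<\frac1p<s<1$. Then the conclusions of Theorem \ref{thm:main} hold almost surely, and so does that of Theorem \ref{thm:euler} if $b$ is bounded.
\end{enumerate}
\end{corollary}

Part (a) covers real analytic noises, and it covers $Z_t=B^H_{t_0+t}-B^H_{t_0}$ for all $H>1$ and $t_0>0$. The restriction on $p$ in (b) enters only because $\dot B^H_0=0$.

The next theorem shows that the threshold of Theorem \ref{thm:main} is sharp for every $p$, even if the noise is chosen freely.

\begin{theorem}\label{thm:sharp}
Let $1\le p\le\infty$ and $0<s<\max\{\frac12,\frac1p\}$. Let $Z$ be any random Lipschitz path with $Z_0=0$. There is a deterministic divergence-free $b\in L^p_t\cC^s_x$ such that, almost surely, \eqref{eq:main} is not well posed and bounded solutions of \eqref{eq:transport} are not unique.
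\end{theorem}

\begin{remark}
Unlike \cite{Ger,SLW}, our results assume incompressibility and concern almost every initial point. Remark \ref{rem:compress} shows that the first restriction cannot be traded for H\"older regularity. We do not treat the endpoint $s=\max\{\frac12,\frac1p\}$, and we do not claim that the exponent in Theorem \ref{thm:all} or the rate in Theorem \ref{thm:euler} is optimal.
\end{remark}

\noindent\textbf{Idea of the analysis.} Take $p=2$ and $Z_t=tv$.
\begin{enumerate}
\item (Well-posedness) If $f$ has frequency $\lambda$, the $L^2_{x,v}$ norm of $\int f(t,x+tv)\dd t$ is at most a constant times $\lambda^{-1/2}\|f\|_{L^2}$. So adding $b_k$ to the drift should move a typical trajectory by $2^{-k(s+1/2)}$. This is less than the wavelength $2^{-k}$ exactly when $s>\frac12$.

We average $b_k$ along the flow of the frequencies below $2^{(1-\eps)k}$. Near the points retained so far, this flow is analytic on a scale much larger than $2^{-k}$, and nonstationary phase applies. Young's inequality transfers the bound to all nearby curves, as in \cite{CG,GaGe}. Points where the average is too large are discarded, as parameters are in KAM theory. On an interval $I$ the discarded set has measure $o(|I|)$, and incompressibility lets us sum over intervals.

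\item (Optimality) Alternating shears with random amplitudes move a particle by more than their wavelength when $s<\frac12$. Backward in time they send almost all the energy of a scalar to infinite frequency.
\end{enumerate}

\section{Auxiliary tools}\label{sec:tools}
\subsection{Reduction and choice of parameters}
Rescaling $v$, we may assume $h(1)=1$. The substitution
\[
\tilde X_{h(t)}=X_t-w_t,\qquad \tilde b(h(t),y)=b(t,y+w_t)/h'(t)
\]
turns \eqref{eq:main} into the same equation with noise $tv$ and a divergence-free drift $\tilde b\in L^p_tW^{s,p}_x$. It commutes with the frequency truncation, and it preserves regular solutions and the total variation of any additional forcing. Under the hypotheses of Theorem \ref{thm:all} we have $\tilde b\in L^\infty_t\cC^\alpha_x$. Unless stated otherwise, we therefore assume $Z_t=tv$ in Sections \ref{sec:tools} and \ref{sec:proof}.

Let $X^k_{u,t}(x,v)$ be the flow of $b^k+v$ from time $u$ to time $t$. For each $v$ it preserves the measure of $\T^d$. Fix $0<\kappa<s-\frac1p$, and choose $\eps,\eta\in(0,1)$ so small that
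\begin{equation}\label{eq:param}
(1-\eps)(1+\kappa)\ge1,\qquad 1+\kappa-(1-\eps)(1-\eta)\Big(1-\frac1p\Big)\le s .
\end{equation}
We use the $q$-variation with $q=2/(1+\eta)$. Put $n_1=\lceil(d+1)p/(p-1)\rceil$ and choose $\theta\in(0,\frac1{40}]$ such that
\begin{equation}\label{eq:Lambda}
\Lambda:=1+17\theta\quad\text{satisfies}\quad\Lambda^{n_1}\le2^{s/2}.
\end{equation}
Finally, let
\[
\delta=\frac{\theta(1-2^{-\kappa})}{8C_0},\qquad k^*=\lfloor(1-\eps)k\rfloor-1\in\{-1,\dots,k-1\}\quad(k\ge0).
\]

\subsection{Good points}
For a real continuous curve $Y$ on $I$ define
\[
N_k^I(Y)=\sum_{\beta\in\mathbb N^d}\frac{2^{-k|\beta|}}{\beta!}\Big[\int_{t_I}^\cdot\partial^\beta b_k(u,Y_u)\dd u\Big]_I .
\]

\begin{lemma}\label{lem:taylor}
Let $J\subset I$ and $F(z)=\int_{t_J}^\cdot b_k(u,Y_u+z_u)\dd u$. For complex paths with $\|z\|_J,\|z'\|_J\le2^{-k-1}$,
\[
\|F(z)\|_J\le C_0N^I_k(Y),\qquad\|F(z)-F(z')\|_J\le C_02^kN^I_k(Y)\|z-z'\|_J .
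\]
\end{lemma}
\begin{proof}
By Taylor's formula, $F(z)=\sum_\beta\frac1{\beta!}\int_{t_J}^\cdot z^\beta\dd A^\beta$, where $A^\beta=\int_{t_I}^\cdot\partial^\beta b_k(u,Y_u)\dd u$. Apply \eqref{eq:young} together with $\|z^\beta\|_J\le2^{-k|\beta|}$ and
\[
\|z^\beta-z'^\beta\|_J\le|\beta|2^{-(k+1)(|\beta|-1)}\|z-z'\|_J\le2^k2^{-k|\beta|}\|z-z'\|_J.\qedhere
\]
\end{proof}

\begin{definition}
The point $(x,v)$ is \emph{$k$-good on $I$} if
\[
N^I_j\big(X^{j^*}_{t_I,\cdot}(x,v)\big)\le\delta2^{-j(1+\kappa)}\qquad\text{for }0\le j\le k .
\]
Every point is $(-1)$-good. A point is \emph{good on $I$} if it is $k$-good for all $k$.
\end{definition}

\begin{lemma}\label{lem:shadow}
Let $(x,v)$ be $k$-good on $I$, and write $X^j=X^j_{t_I,\cdot}(x,v)$.
\begin{enumerate}
\item[(i)] $\|X^k-X^j\|_I\le\theta2^{-(j+1)(1+\kappa)}$ for $-1\le j\le k$.
\item[(ii)] Let $J\subset I$ and let $e$ be a complex path with $\|e\|_J\le2^{-k-3}$. The equation
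\begin{equation}\label{eq:z}
z=e+\int_{t_J}^\cdot\big(b^k(u,X^k_u+z_u)-b^k(u,X^k_u)\big)\dd u
\end{equation}
has exactly one solution $z(e)$ with $\|z(e)\|_J\le2^{-k-2}$. It depends holomorphically on $e$. The map $e\mapsto z(e)-e$ vanishes at $0$ and is $\theta$-Lipschitz for $\|\cdot\|_J$. For real $e$, $z(e)$ is the only real solution of \eqref{eq:z}.
\end{enumerate}
\end{lemma}
\begin{proof}
The case $k=-1$ is trivial. Suppose first that a real curve $\hat X$ satisfies
\begin{equation}\label{eq:close}
\|\hat X-X^{j^*}\|_I\le2^{-j-2}\qquad\text{for }0\le j\le k ,
\end{equation}
and consider \eqref{eq:z} with $\hat X$ in place of $X^k$. Write $b^k=\sum_{j\le k}b_j$ and apply Lemma \ref{lem:taylor} to $b_j$ around $X^{j^*}$. On the ball $\|z\|_J\le2^{-k-2}$, the integral term has Lipschitz constant at most $C_0\delta\sum_j2^{-j\kappa}=\theta/8$. The contraction principle gives all the claims of (ii) for $\hat X$. Indeed, the Picard iterates are holomorphic in $e$ and real for real $e$, and real solutions are unique because $b^k$ is Lipschitz in space with an integrable constant.

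We now prove by induction that
\begin{equation}\label{eq:step}
\|X^i-X^{i-1}\|_I\le2C_0\delta2^{-i(1+\kappa)},\qquad0\le i\le k .
\end{equation}
Assume this for $i<k$. By \eqref{eq:param} we have $(j^*+1)(1+\kappa)\ge j-2$. Hence, for $j\le k$,
\[
\|X^{k-1}-X^{j^*}\|_I\le4C_0\delta2^{-(j^*+1)(1+\kappa)}\le16C_0\delta2^{-j}\le2^{-j-2}.
\]
So $\hat X=X^{k-1}$ satisfies \eqref{eq:close}. The difference $X^k-X^{k-1}$ solves the corresponding equation on $I$ with $e=\int_{t_I}^\cdot b_k(u,X^{k-1}_u)\dd u$. Lemma \ref{lem:taylor} gives $\|e\|_I\le C_0\delta2^{-k(1+\kappa)}\le2^{-k-3}$, and \eqref{eq:step} follows for $i=k$.

Summing \eqref{eq:step} gives (i). The same sum shows that $\hat X=X^k$ satisfies \eqref{eq:close}, which gives (ii).
\end{proof}

If $(x,v)$ is good on $I$, part (i) shows that
\[
\Phi^I_t(x)=\lim_{k\to\infty}X^k_{t_I,t}(x,v)
\]
exists uniformly in $t\in I$. We suppress $v$ from this notation.

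\begin{lemma}\label{lem:two}
If $(x,v)$ and $(x',v)$ are good on $I$, then for all $k$ and all $t\in I$,
\[
\big|X^k_{t_I,t}(x,v)-X^k_{t_I,t}(x',v)-(x-x')\big|\le17\theta|x-x'| .
\]
The same bound holds for $\Phi^I_t$.
\end{lemma}
\begin{proof}
Let $r=|x-x'|$. Let $j$ be the largest integer in $[-1,k]$ with $r\le2^{-j-3}$, and let $j=-1$ if there is none. With $j$ in place of $k$, the left side is at most $\theta r$. This follows from Lemma \ref{lem:shadow}(ii) with $e=x'-x$ if $j\ge0$, and it is trivial if $j=-1$. If $j<k$, then $r>2^{-j-4}$. By Lemma \ref{lem:shadow}(i), passing from $j$ to $k$ then moves each of the two curves by at most $\theta2^{-j-1}\le8\theta r$.
\end{proof}

\section{Well-posedness and convergence rate}\label{sec:proof}
Fix $R\ge1$ and let $\Omega=\T^d\times\{|v|\le R\}$. It suffices to prove the theorems for $|v|\le R$, and constants may depend on $R$. The central estimate is the following averaging lemma.

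\begin{lemma}\label{lem:avg}
Let $I\subset[0,1]$, $k\ge0$ and $\ell=2^{-k^*}$. Let $G\subset\Omega$ be the set of points that are $k^*$-good on $I$. If $k\geq1$, assume that $f(u,\cdot)$ has spectrum in $2^{k-2}\le|\xi|\le2^k$. Then
\[
\int_G\Big[\int_{t_I}^\cdot f\big(u,X^{k^*}_{t_I,u}(x,v)\big)\dd u\Big]_I^p\dd x\dd v\lesssim\big(|I|^\eta\ell^{1-\eta}\big)^{p-1}\|f\|^p_{L^p(I\times\T^d)} .
\]
\end{lemma}
\begin{proof}
If $|I|\le\ell$, the claim follows from H\"older's inequality and measure preservation. So let $|I|>\ell$, which forces $k\ge1$. Write
\[
X=X^{k^*},\qquad\lambda=2^k,\qquad M=\lceil\lambda^{\eps/4}\rceil,\qquad n_0=\lceil4/\eps\rceil+1,\qquad r_0=6^{-n_0}\ell/100 .
\]
Note that $\lambda\ell\ge\lambda^\eps$. Until the last step we work in $L^2$ and allow $f$ to have spectrum in $\lambda/8\le|\xi|\le2\lambda$.

\emph{Step 1: the flow near $G$.} For $J\subset I$ of length $T$, let $G_J$ be the image of $G$ under $(x,v)\mapsto(X_{t_I,t_J}(x,v),v)$. Define the distance
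\[
d_J\big((y,v),(y_0,v_0)\big)=|y-y_0|+T|v-v_0|,
\]
and let $U_J(r)$ be the open $r$-neighborhood of $G_J$.

Let $(y_0,v_0)\in G_J$. The difference $X_{t_J,t}(y,v)-X_{t_J,t}(y_0,v_0)$ solves \eqref{eq:z}, at level $k^*$, with
\[
e_t=y-y_0+(t-t_J)(v-v_0),\qquad\|e\|_J\le2d_J .
\]
By Lemma \ref{lem:shadow}(ii), this difference extends holomorphically to the complex ball $d_J<\ell/16$, where it is bounded by $2d_J$. On $U_J(\ell/16)$ the Lipschitz bound in that lemma gives, for $t\in J$,
\begin{equation}\label{eq:jac}
|\partial_yX_{t_J,t}-\mathrm{Id}|\le\tfrac18,\qquad|\partial_vX_{t_J,t}-(t-t_J)\mathrm{Id}|\le\tfrac T4 .
\end{equation}
On $U_J(\ell/50)$, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\partial_y^\beta\partial_v^\gamma X_{t_J,t}|\le C_{\beta,\gamma}\,\ell^{1-|\beta|-|\gamma|}T^{|\gamma|},\qquad|\beta|+|\gamma|\ge1 .
\end{equation}
Moreover, if $J'\subset J$ and $r\le\ell/100$, then
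\begin{equation}\label{eq:nest}
(y,v)\mapsto\big(X_{t_J,t_{J'}}(y,v),v\big)\quad\text{maps }U_J(2r)\text{ into }U_{J'}(6r).
\end{equation}
If $T\ge\ell/2$ and $r\le\ell/50$, then $|v|\le R+1$ on $U_J(r)$, so this set has bounded measure.

\emph{Step 2: distant times are almost orthogonal.} Let $T\ge\ell$ and $r_0\le r\le\ell/100$. Mollifying an indicator function, choose a smooth $\chi$ supported in $U_J(2r)$ with $\mathbf 1_{U_J(r)}\le\chi\le1$ and
\[
|\partial_y^\beta\partial_v^\gamma\chi|\le C_{\beta,\gamma}\ell^{-|\beta|-|\gamma|}T^{|\gamma|}.
\]
We claim that for $u,t\in J$ with $t-u\ge T/M$,
\begin{equation}\label{eq:far}
\Big|\int\chi\,f(t,X_{t_J,t})\overline{f(u,X_{t_J,u})}\dd y\dd v\Big|\lesssim\lambda^{-1}\|f(t)\|_{L^2}\|f(u)\|_{L^2}.
\end{equation}
Expanding both factors in Fourier series leads to integrals $\int\chi e^{i\Psi}$ with
\[
\Psi=\xi\cdot X_{t_J,t}-\xi'\cdot X_{t_J,u},\qquad\lambda/8\le|\xi|,|\xi'|\le2\lambda .
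\]
We use the rescaled variables $(y/\ell,Tv/\ell)$. In these variables all derivatives of $\chi$ are bounded. By \eqref{eq:cauchy}, so are all derivatives of positive order of $\psi=\Psi/(\lambda\ell)$ on the support of $\chi$.

To bound $\nabla\psi$ from below at a point of this support, differentiate in the direction
\[
\dot v=\xi/|\xi|,\qquad\dot y=-(\partial_yX_{t_J,u})^{-1}\partial_vX_{t_J,u}\,\dot v .
\]
By \eqref{eq:jac} we have $|\dot y|\le2T$, so this direction has rescaled length at most $3T/\ell$. The derivative of $X_{t_J,u}$ in this direction is zero. By the flow property, the derivative of $\Psi$ is therefore $\xi\cdot\partial_vX_{u,t}\,\dot v$, evaluated at $(X_{t_J,u}(y,v),v)$. By \eqref{eq:nest} this point lies in $U_{[u,t]}(\ell/16)$. Applying \eqref{eq:jac} on the interval $[u,t]$, we see that the derivative is at least $\frac34|\xi|(t-u)$. Hence
\[
|\nabla\psi|\ge\frac1{32M}.
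\]
Integrate by parts $N$ times with the operator $(i\lambda\ell|\nabla\psi|^2)^{-1}\nabla\psi\cdot\nabla$. There are no boundary terms, since $e^{i\Psi}$ and $\nabla\psi$ are periodic in $y$. Each integration costs at most a constant times $M^2/(\lambda\ell)\lesssim\lambda^{-\eps/2}$, so
\[
\Big|\int\chi e^{i\Psi}\dd y\dd v\Big|\le C_N\lambda^{-N\eps/2}.
\]
The Fourier coefficients of $f(t)$ have $\ell^1$ norm $\lesssim\lambda^{d/2}\|f(t)\|_{L^2}$. Taking $N\ge2(d+1)/\eps$ proves \eqref{eq:far}.

\emph{Step 3: the estimate on one interval.} Put
\[
\mathcal E(J,r)=\int_{U_J(r)}\Big|\int_Jf(u,X_{t_J,u}(y,v))\dd u\Big|^2\dd y\dd v .
\]
If $T>\ell$, divide $J$ into $\min\{M,\lceil T/\ell\rceil\}$ equal intervals $J_i$. Each has length at least $\ell/2$. Bound $\mathbf 1_{U_J(r)}$ by $\chi$ and expand the square. Pairs of equal or adjacent intervals are estimated by the Cauchy--Schwarz inequality, \eqref{eq:nest} and measure preservation. All other pairs are estimated by \eqref{eq:far}. For $r_0\le r\le\ell/100$ this gives
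\[
\mathcal E(J,r)\le3\sum_i\mathcal E(J_i,6r)+C\lambda^{-1}\|f\|^2_{L^2(J\times\T^d)} .
\]
Start from $r=r_0$ and iterate. Since $T/\ell\le\lambda$, after at most $n_0$ steps all intervals $J'$ have length in $[\ell/2,\ell]$. For such intervals, the Cauchy--Schwarz inequality and measure preservation give $\mathcal E(J',r)\lesssim\ell\|f\|^2_{L^2(J'\times\T^d)}$. Writing $A_J=\int_Jf(u,X_{t_I,u}(x,v))\dd u$, we conclude that
\begin{equation}\label{eq:L2}
\int_G|A_J|^2\dd x\dd v\lesssim\ell\,\|f\|^2_{L^2(J\times\T^d)}\qquad\text{for every }J\subset I .
\end{equation}
For $|J|\le\ell$ this bound is immediate, and it remains true with $A_J$ replaced by $\bar A_J=\int_J|f(u,X_{t_I,u})|\dd u$.

\emph{Step 4: variation and interpolation.} Let $\mathcal D_m$ be the partition of $I$ into $2^m$ equal intervals, and let $m_0$ be the first $m$ with $2^{-m}|I|\le\ell$. Any subinterval of $I$ is a union of at most two members of each $\mathcal D_m$, $m\le m_0$, and at most two pieces of members of $\mathcal D_{m_0}$. Disjoint subintervals use distinct members and disjoint pieces. By Minkowski's inequality,
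\[
\Big[\int_{t_I}^\cdot f(u,X_{t_I,u})\dd u\Big]_I\lesssim\sum_{m\le m_0}\Big(\sum_{J\in\mathcal D_m}|A_J|^q\Big)^{1/q}+\Big(\sum_{J\in\mathcal D_{m_0}}\bar A_J^q\Big)^{1/q}.
\]
Passing from $\ell^q$ to $\ell^2$ at level $m$ costs a factor $2^{m\eta/2}$. By \eqref{eq:L2} and $2^{m_0}\le2|I|/\ell$, the left side therefore has $L^2(G)$ norm $\lesssim(|I|^\eta\ell^{1-\eta})^{1/2}\|f\|_{L^2}$. Its $L^1(G)$ norm is $\lesssim\|f\|_{L^1}$ by measure preservation.

Compose with the multiplier $\varphi(2^{-k-1}D_x)-\varphi(2^{-k+2}D_x)$. It is uniformly bounded on $L^1$ and $L^2$, its symbol vanishes outside $\lambda/8\le|\xi|\le2\lambda$, and it fixes the functions in the statement. The Marcinkiewicz theorem, applied to the resulting sublinear operator, gives the claim.
\end{proof}

Let $B_I\subset\Omega$ be the set of points that are not good on $I$, and let $B^v_I\subset\T^d$ be its section at $v$.

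\begin{lemma}\label{lem:bad}
We have $|B_I|\lesssim|I|^{\eta(p-1)}\int_I\|b(t)\|^p_{W^{s,p}}\dd t$.
\end{lemma}
\begin{proof}
A point at which goodness first fails at level $k$ is $k^*$-good. Apply Lemma \ref{lem:avg} to each $\partial^\beta b_k$ and sum over $\beta$ using \eqref{eq:bern}. This gives
\begin{equation}\label{eq:Nk}
\int_GN^I_k\big(X^{k^*}_{t_I,\cdot}\big)^p\dd x\dd v\lesssim\big(|I|^\eta2^{-k(1-\eps)(1-\eta)}\big)^{p-1}\|b_k\|^p_{L^p(I\times\T^d)} .
\end{equation}
By Chebyshev's inequality and \eqref{eq:param}, these points form a set of measure $\lesssim|I|^{\eta(p-1)}2^{ksp}\|b_k\|^p_{L^p(I\times\T^d)}$. Sum over $k$.
\end{proof}

In particular, $\sum_I|B_I|<\infty$, where the sum runs over all dyadic intervals of $[0,1]$. So for almost every $v$,
\begin{equation}\label{eq:beta}
\beta_m:=\sum_{I\text{ dyadic},\ |I|\le2^{-m}}|B^v_I|\longrightarrow0\qquad(m\to\infty).
\end{equation}
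We fix such a $v$ and say that $x$ is good on $I$ if $x\notin B^v_I$.

Let $I_1,\dots,I_N$ be consecutive intervals. We say that $x$ is \emph{good along} $I_1,\dots,I_N$ if each $x_i$ is good on $I_i$, where $x_1=x$ and $x_{i+1}$ is the endpoint of the curve $\Phi^{I_i}(x_i)$. In this case $\Gamma(x)$ denotes the concatenation of these curves.

\begin{lemma}\label{lem:chain}
The set of points that are not good along $I_1,\dots,I_N$ has measure at most $\sum_i|B^v_{I_i}|$. There is $C_N$ with the following property. Let $x$ be good along these intervals, let $k\ge C_N$, and let
\[
Y_t=x+(t-t_{I_1})v+\int_{t_{I_1}}^tb^k(u,Y_u)\dd u+e_t ,
\]
where $e$ is continuous, starts from $0$ and has total variation $V\le2^{-k}/C_N$. Then
\begin{equation}\label{eq:stab}
\sup_t|Y_t-\Gamma_t(x)|\le C_N\big(V+2^{-k(1+\kappa)}\big).
\end{equation}
\end{lemma}
\begin{proof}
On its domain, $\Phi^I_t$ is a pointwise limit of measure-preserving maps. By Fatou's lemma, the preimage of an open set $A$ has measure at most $|A|$. By outer regularity the same holds for Borel sets. So the points that first fail on $I_i$ have measure at most $|B^v_{I_i}|$.

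Let $\Delta_i=|Y_{t_{I_i}}-x_i|$. On $I_i$, the difference $Y-X^k_{t_{I_i},\cdot}(x_i,v)$ solves \eqref{eq:z} with a forcing of norm at most $\Delta_i+2V$. If this is at most $2^{-k-3}$, Lemma \ref{lem:shadow} gives
\[
\sup_{I_i}|Y-\Gamma(x)|\le2(\Delta_i+2V)+2^{-k(1+\kappa)}.
\]
We have $\Delta_1=0$. For $C_N$ large, induction on $i$ gives both the required smallness and \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence.} Let $E_m$ be the set of points that are good along the dyadic intervals of length $2^{-m}$. By Lemma \ref{lem:chain} and \eqref{eq:beta}, $\sum_m|E_m^c|<\infty$. So almost every $x$ belongs to $E_m$ for all large $m$. For such $x$, \eqref{eq:stab} with $e=0$ shows that $X^k(x)$ converges to $X(x):=\Gamma(x)$ at the rate $2^{-k(1+\kappa)}$. In particular $\Gamma(x)$ does not depend on $m$. Letting $\kappa$ run through a sequence proves (ii).

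Each $X_t$ preserves measure, being an almost everywhere limit of such maps. For every continuous periodic $g$,
\[
\iint|b^k(u,X^k_u)-b(u,X_u)|\le\|b^k-b\|_{L^1}+2\|b-g\|_{L^1}+\iint|g(u,X^k_u)-g(u,X_u)| .
\]
Hence the left side tends to $0$, and $X(x)$ solves \eqref{eq:main} for almost every $x$. Since $17\theta<\frac12$, Lemma \ref{lem:two} shows that $X_t$ is bi-Lipschitz on $E_m$ with constant $2^{2^m}$. This proves (iii), and it shows that $X_t$ is injective on a periodic set of full measure.

\emph{Uniqueness.} Let $Y$ be a regular solution with constant $L$. Fix $m$, let $k\geq m$, and omit $v$ from the notation. For a dyadic interval $I$ put
\[
D_I=\sup_{t\in I}|Y_t-X^k_{t_I,t}(Y_{t_I})| .
\]
Let $I'$ and $I''$ be the left and right halves of $I$. If $Y_{t_{I''}}$ and $X^k_{t_I,t_{I''}}(Y_{t_I})$ are both good on $I''$, Lemma \ref{lem:two} gives
\begin{equation}\label{eq:rec}
D_I\le\Lambda(D_{I'}+D_{I''}).
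\end{equation}
Let $\mathcal G$ be the event that this goodness condition holds for all dyadic $I$ with $|I|\le2^{-m}$, and that $Y_{t_I}$ and $X^k_{0,t_I}(Y_0)$ are good on $I$ for all dyadic $I$ with $|I|=2^{-m}$. All the points involved have densities bounded by $L$, so $\PP(\mathcal G^c)\le2L\beta_m$.

Take $n=n_1k$. For $|I|=2^{-n}$, H\"older's inequality and the choice of $n_1$ give
\[
\int_I\|\nabla b^k(u)\|_{L^\infty}\dd u\lesssim2^{k(d+1)}2^{-n(1-1/p)}\le1 .
\]
By Gronwall's lemma, $D_I\lesssim\int_I|b-b^k|(u,Y_u)\dd u$ for these intervals. On $\mathcal G$, iterate \eqref{eq:rec} from level $m$ to level $n$, and apply Lemma \ref{lem:two} on the $2^m$ intervals of level $m$. We obtain
\[
\sup_t|Y_t-X^k_t(Y_0)|\le C_m\Lambda^{n_1k}\int_0^1|b-b^k|(u,Y_u)\dd u .
\]
By \eqref{eq:Lambda}, the right side has expectation $\lesssim C_mL\,2^{ks/2}2^{-ks}$. Also $X^k(Y_0)\to X(Y_0)$ almost surely. Letting $k\to\infty$ gives $\PP(Y\ne X(Y_0))\le2L\beta_m$, and letting $m\to\infty$ proves (i).

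Finally, return to the original variables. Formula \eqref{eq:push} defines a bounded solution of \eqref{eq:transport}, and by (i) there is no other. Since $X_t$ preserves measure and is injective almost everywhere, \eqref{eq:push} means that $\rho_t\circ X_t=\rho_0$. This proves (iv).
\end{proof}

The next proof compares an arbitrary solution with nearby good trajectories. The use of a maximal function at only one of the two curves follows an idea from \cite{CC}.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $P$ with $d+1<P<\frac1{1-\alpha}$. We use the preceding results with $p=2$ and $s\in(\frac12,\alpha)$. We take the parameters so small that, in addition,
\[
P(1+\kappa-\alpha)<(1-\eps)(1-\eta),\qquad\Lambda<2^{\frac{P-1}d-1}.
\]
By \eqref{eq:bern}, $N^I_k\lesssim|I|2^{-k\alpha}$ everywhere. Together with \eqref{eq:Nk}, this yields
\[
\int_G(N^I_k)^P\dd x\dd v\lesssim|I|^{P-1}2^{-k\alpha P}2^{-k(1-\eps)(1-\eta)} .
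\]
The proof of Lemma \ref{lem:bad} then gives $|B_I|\lesssim|I|^{P-1}$.

For a dyadic interval $I$ with halves $I',I''$, let $B^+_I$ consist of $B^v_I$ and the points that are not good along $I',I''$. By Lemma \ref{lem:chain}, $\int|B^+_I|\dd v\lesssim|I|^{P-1}$. For $y\notin B^+_I$, the same lemma shows that $\Phi^I(y)$ is the concatenation of the corresponding curves on $I'$ and $I''$. It solves the equation on $I$, because $b^k\to b$ uniformly.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and put
\[
\mu_I=\mathcal M\mathbf 1_{B^+_I}\big(X_{t_I}(x)\big)+|I|^P .
\]
Since $d\ge2$, the weak $(1,1)$ inequality implies $\int_{\T^d}(\mathcal M\mathbf 1_B)^{1/d}\lesssim|B|^{1/d}$. By measure preservation and Jensen's inequality, $\int_\Omega\mu_I^{1/d}\lesssim|I|^{(P-1)/d}$. Our choice of $\Lambda$ therefore gives, for almost every $(x,v)$,
\begin{equation}\label{eq:Sm}
S_m:=\sum_{n\ge m}\Lambda^n\sum_{|I|=2^{-n}}\mu_I^{1/d}\longrightarrow0\qquad(m\to\infty).
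\end{equation}
Fix such a point $(x,v)$, and take $m$ large with $x\in E_m$ and $S_m\le\frac12$.

Suppose that $Y\ne X(x)$ is another solution. Let $I_0$ be the first dyadic interval of length $2^{-m}$ on which the two differ, and let $r=\sup_{I_0}|Y-X(x)|>0$. For dyadic $I\subset I_0$ put $r_I=2r\mu_I^{1/d}\le r$. The ball of radius $r_I$ around $Y_{t_I}$ lies in the ball of radius $2r$ around $X_{t_I}(x)$, and it occupies a fraction $\mu_I$ of its volume. By the definition of $\mu_I$, it contains a point $y_I\notin B^+_I$. Put
\[
D_I=\sup_I|Y-\Phi^I(y_I)| .
\]
By Lemma \ref{lem:two}, on $I'$ we have $|Y-\Phi^I(y_I)|\le D_{I'}+\Lambda(r_I+r_{I'})$. Applying the lemma again on $I''$ gives
\[
D_I\le\Lambda(D_{I'}+D_{I''})+4(r_I+r_{I'}+r_{I''}).
\]
Both curves solve the equation, so $D_I\le r_I+C|I|D_I^\alpha$. Hence $D_I\lesssim r_I+|I|^{1/(1-\alpha)}$. Iterate the recursion down to level $n$. Since $\Lambda^n2^n2^{-n/(1-\alpha)}\to0$, letting $n\to\infty$ gives $D_{I_0}\lesssim rS_m$.

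Finally, $X_{t_{I_0}}(x)=Y_{t_{I_0}}$ is good on $I_0$. By Lemma \ref{lem:two},
\[
r\le D_{I_0}+\Lambda r_{I_0}\le CrS_m ,
\]
with $C$ independent of $m$ and $Y$. For large $m$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
We work in the original variables, in which \eqref{eq:stab} holds unchanged. Let
\[
g_k(u,y)=\sup_{|z|\le2^{-k}}|\nabla b^k(u,y+z)| .
\]
Taylor's formula and \eqref{eq:bern} give $\|g_k\|_{L^1}\lesssim\|\nabla b^k\|_{L^1}\lesssim2^{k(1-s)}$. By measure preservation and summation over $k$, for almost every $x$ there is $C$ such that
\[
\int_0^1g_k(u,X_u(x))\dd u\le Ck^22^{k(1-s)},\qquad k\ge1 .
\]
The scheme \eqref{eq:euler} solves the equation with drift $b^k$ and the additional forcing
\[
e_t=\int_0^t\big(b^k(u,\bar X^n_{\tau_n(u)})-b^k(u,\bar X^n_u)\big)\dd u .
\]
The fields $b^k$ are uniformly bounded and $Z$ is Lipschitz. So $|\bar X^n_u-\bar X^n_{\tau_n(u)}|\le C/n\le2^{-k-1}$ for large $n$.

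Let $t_*$ be the first time at which $|\bar X^n-X|=2^{-k-1}$, or $t_*=1$ if there is none. Since $n\ge2^{k(2-1/p)}$, the total variation of $e$ on $[0,t_*]$ is at most
\[
Cn^{-1}k^22^{k(1-s)}\le Ck^22^{-k(1+s-1/p)}\le C'2^{-k(1+\kappa)} .
\]
Apply \eqref{eq:stab} with $e$ stopped at $t_*$. It gives $\sup_{[0,t_*]}|\bar X^n-X|\le C2^{-k(1+\kappa)}$. For large $n$ this is less than $2^{-k-1}$, so $t_*=1$. Since $2^k\ge\frac12n^{p/(2p-1)}$ and $\kappa<s-\frac1p$ is arbitrary, the theorem follows.
\end{proof}

\section{Optimality}\label{sec:optimal}
The construction uses alternating sine shears with random phases, which go back to Pierrehumbert \cite{Pie}. The idea of letting them act through a central limit scaling is due to Hess-Childs and Rowan \cite{HR}, who proved nonuniqueness of trajectories for $\alpha<\frac12$. We need a version for flows and for all $p$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
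\emph{The drift.} Choose a small $a>0$ and define $n_k$ and $a_k$ for $k\ge2$ as follows.
\begin{itemize}
\item If $s<\frac12$, take $s+2a<\frac12$, $n_k=\lfloor2^k/k\rfloor$ and $a_k=2^{-k(1/2-2a)}$.
\item Otherwise $s<\frac1p$. Take $s+2a<\frac1p$, $n_k=1$ and $a_k=2^{2ak}$.
\end{itemize}
Let $t_k=\sum_{j>k}n_j2^{-j}/j$, so that $t_1<1$ and $t_k\downarrow0$. Divide $[t_k,t_{k-1}]$ into $n_k$ intervals $T_{k,j}$ of length $2^{-k}/k$. Let $i_k\in\{1,2\}$ alternate with $k$, and let $g_{k,j}$ be independent standard complex Gaussian variables, independent of $Z$. Define
\[
b(t,x)=a_k\operatorname{Re}\big(g_{k,j}e^{i2^kx_{i_k}}\big)\mathbf e_{i_{k-1}}\qquad\text{for }t\in T_{k,j},
\]
and $b=0$ for $t>t_1$. This field is divergence-free. Almost surely $\max_j|g_{k,j}|\le k$ for large $k$, and then $\|b(t)\|_{\cC^s}\lesssim ka_k2^{ks}$ on $[t_k,t_{k-1}]$. In both cases $b\in L^p_t\cC^s_x$ almost surely.

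Fix a Lipschitz path $Z$ and use the coordinates $y=x-Z_t$. The flow from $t_k$ to $t_{k-1}$ is the shear
\[
\Theta_k(y)=y+\operatorname{Re}\big(c_ke^{i2^ky_{i_k}}\big)\mathbf e_{i_{k-1}},\qquad c_k=a_k\sum_jg_{k,j}\int_{T_{k,j}}e^{i2^kZ^{i_k}_t}\dd t .
\]
For large $k$ the phase varies by at most $1$ on $T_{k,j}$, so each integral has modulus at least $2^{-k-1}/k$. The $c_k$ are thus independent, rotation invariant complex Gaussian variables, and in both cases
\begin{equation}\label{eq:ck}
2^k(\E|c_k|^2)^{1/2}\ge2^{ak}\qquad\text{for large }k .
\end{equation}

\emph{Loss of energy.} Fix a large $k_0$. Let $\rho$ be the solution of \eqref{eq:transport} on $(0,1]$ which at time $t_{k_0}$ equals $\sqrt2\cos(2^{k_0}y_{i_{k_0}})$. It is bounded, and $\|\rho_t\|_{L^2}=1$ for $t>0$. Since $b$ is integrable, $\rho$ has a weak limit $\rho_0$ at time $0$ and is a weak solution on $[0,1]$.

Let $f_k$ be $\rho_{t_k}$ in the coordinates $y$. Then $f_k=f_{k-1}\circ\Theta_k$ for $k>k_0$. In terms of the Bessel functions $J_m$,
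\[
e^{i\xi\cdot\Theta_k(y)}=\sum_{m\in\mathbb Z}i^mJ_m\big(\xi_{i_{k-1}}|c_k|\big)\,e^{im\arg c_k}\,e^{i(\xi+m2^k\mathbf e_{i_k})\cdot y}.
\]
The variable $\arg c_k$ is uniform and independent of $|c_k|$ and $f_{k-1}$. Cross terms therefore vanish in expectation: the expected energy of the mode $\xi$ is sent to the modes $\xi+m2^k\mathbf e_{i_k}$ in the proportions $\E J_m(\xi_{i_{k-1}}|c_k|)^2$. These proportions sum to $1$, and $\sup_m|J_m(r)|\le C|r|^{-1/3}$ by \cite{Lan}.

Put
\[
\mathcal E_k=\E\sum_{|\xi_{i_k}|<2^{k-1}}|\hat f_k(\xi)|^2 ,
\]
so that $\mathcal E_{k_0}=0$. For each $\xi$, at most one $m$ satisfies $|\xi_{i_k}+m2^k|<2^{k-1}$. Treating separately the modes of $f_{k-1}$ with $|\xi_{i_{k-1}}|<2^{k-2}$ and the others, and using \eqref{eq:ck}, we get
\[
\mathcal E_k\le\mathcal E_{k-1}+C\,\E\big(2^{k-2}|c_k|\big)^{-2/3}\le\mathcal E_{k-1}+C2^{-2ak/3}.
\]
Fatou's lemma now gives $\E\|\rho_0\|^2_{L^2}\le\liminf_k\mathcal E_k\le C2^{-2ak_0/3}$. Consequently, almost surely there is $k_0$ for which
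\begin{equation}\label{eq:gain}
\|\rho_0\|_{L^2}<1=\|\rho_1\|_{L^2}.
\end{equation}
This event is jointly measurable in $Z$ and $(g_{k,j})$. By Fubini's theorem we can fix the $g_{k,j}$ so that $b\in L^p_t\cC^s_x$ and the event holds for almost every $Z$.

If \eqref{eq:main} were well posed, \eqref{eq:push} and Jensen's inequality would give $\|\rho_1\|_{L^2}\le\|\rho_0\|_{L^2}$, contradicting \eqref{eq:gain}. Moreover, a weak limit of the solutions with drifts $b^k$ and initial datum $\rho_0$ is a bounded solution whose $L^2$ norm never exceeds $\|\rho_0\|_{L^2}$. It differs from $\rho$.
\end{proof}

\begin{remark}\label{rem:compress}
Without incompressibility, a random constant need not produce any flow with bounded densities, even for $b\in\cC^\alpha$ with $\alpha$ close to $1$. Let $D\in\cC^\alpha([0,1])$ be the Cantor function whose gaps of generation $k$ have length $\lesssim2^{-k/\alpha}$. On these gaps $D$ takes the values $j2^{-k}$ with $j$ odd. Let $b=-D(x_1)\mathbf e_1$ for $0\le x_1\le1$, extended to a periodic $\cC^\alpha$ field.

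For almost every $v_1\in(0,1)$ there is $c>0$ with $|v_1-j2^{-k}|\ge c2^{-k}k^{-2}$ for all $j$ and all $k\geq1$. Hence
\[
\int_0^1\frac{\mathrm dy}{|v_1-D(y)|}\le C\sum_k2^{-k/\alpha}2^kk^2<\infty .
\]
For $Z_t=tv$, every solution that starts sufficiently near the hyperplane $x_1=D^{-1}(v_1)$ therefore reaches it before time $1$ and stays there.
\end{remark}

\appendix
\section{Auxiliary proofs}\label{app}
\begin{proof}[Proof of Corollary \ref{cor:gauss}]
In Section \ref{sec:proof}, the conclusions for given $(w,v)$, or $(w,x,v)$, were deduced from conditions such as \eqref{eq:beta} and \eqref{eq:Sm}, which are Borel in these variables. By Fubini's theorem, they hold almost surely when $w$ is random and $v$ is independent of $w$ and has a density.

(a) The covariance of $\dot Z^1$ is continuous and positive on the diagonal. So $[0,1]$ splits into finitely many intervals $I$ on which $\E\dot Z^1_t\dot Z^1_{t_I}>0$. On such an interval put
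\[
v=\dot Z_{t_I},\qquad h(t)=\frac{\E(Z^1_t-Z^1_{t_I})\dot Z^1_{t_I}}{\E(\dot Z^1_{t_I})^2},\qquad w_t=Z_t-Z_{t_I}-h(t)v .
\]
Then $h\in\cC^1$, $h'>0$ on $I$, and $w$ is independent of $v$. Theorems \ref{thm:main} and \ref{thm:all} apply on each $I$. The resulting flows preserve measure, so they can be composed. Uniqueness follows interval by interval, since the restriction of a regular solution is regular.

(b) The assumption gives $(H-1)(p-1)<1$. Choose $\beta>H$ with $(\beta-1)(p-1)<1$, and let
\[
\zeta=\int_0^1u^{\beta-H-\frac12}\dd W_u .
\]
This is a nondegenerate Gaussian vector. By \eqref{eq:fbm}, the covariance of $B^H_t$ and $\zeta$ is
\[
c_H\int_0^t(t-u)^{H-\frac12}u^{\beta-H-\frac12}\dd u\ \mathrm{Id}=c\,t^\beta\,\mathrm{Id},\qquad c\ne0 .
\]
Thus $B^H_t=w_t+t^\beta v$, where $v$ is a nonzero multiple of $\zeta$ and $w$ is a $\cC^1$ process independent of $v$. Since $t^{-(\beta-1)(p-1)}$ is integrable, Assumption \ref{ass} holds with $h(t)=t^\beta$.
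\end{proof}

\end{document}
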